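# Geometric approximation for the critical contact process under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the theorems of Kolmogorov and Yaglom for the symmetric contact process on any countable group on which the critical triangle diagram is finite. The expected number of infected sites converges, the probability of surviving to time $t$ is asymptotic to a constant over $t$, and the population conditioned on survival is asymptotically geometric. We also obtain the tail of the total infection time, the behavior in the critical window and the slope of the survival probability at the critical point. The proof needs neither a small parameter nor the lace expansion. It rests on an ergodic theorem for the process seen from an infected site. We apply the results to all regular trees of degree at least three, to spread-out processes on all finitely generated nonamenable groups, and to high-dimensional lattices.

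## 1. Introduction

Geometric and exponential laws are expected to describe rare events in many dependent systems [3], but proofs usually rely on a good deal of independence. A basic example is the critical Galton–Watson process with finite variance. By the theorems of Kolmogorov and Yaglom [27], it survives for $n$ generations with probability asymptotic to a constant over $n$, and its size given survival is approximately geometric. Peköz and Röllin [18] and Peköz, Röllin and Ross [19] bounded the error in this approximation, using the size-biased tree of [16]. These arguments, and their spatial relatives [4, 20], use the independence of different families.

The same laws should hold for a critical population whose members interact, provided that the interaction is negligible on large scales. The standard test case is the contact process, and the standard expression of negligible interaction is the triangle condition of Aizenman and Newman [2]. Barsky and Wu [5] showed that this condition determines several critical exponents of the contact process, through bounds that match up to constants. Exact asymptotics have required much more. For sufficiently spread-out processes on $\mathbb Z^d$, $d>4$, van der Hofstad and Holmes [11] deduced the theorems of Kolmogorov and Yaglom from the lace expansions of van der Hofstad and Sakai [12, 13]. That route uses Fourier analysis and a small parameter. Our main result is that finiteness of the triangle diagram suffices, on any group.

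As in [16, 19], we follow the line of descent of an individual chosen from the size-biased population. The families that branch off this line now obstruct it. The triangle condition says that the total obstruction caused by the past is tight. A local modification therefore produces times at which the line almost regenerates, and a coupling at these times gives an ergodic theorem. It follows that the population size is close to a martingale whose variance grows at a rate proportional to its value, and this identifies the limit laws.

Several ingredients have antecedents. Local modification is used with the triangle condition in [2]. Forgetting the past through repeated separation underlies constructions of incipient infinite clusters [8, 14]. Swart [24, 25] obtained harmonic functions of the contact process by duality, and the supermartingale in the proof of Theorem 2.2 is his idea [25]. Averaging a quadratic variation to find a branching rate is familiar from [9]. The last step toward the survival probability is in the spirit of [7, 11].

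The first application is to regular trees, where the mean population was known to be bounded [17] but, to our knowledge, no Yaglom law was available. The second is to nonamenable groups. The third is to $\mathbb Z^d$, where we cover the nearest-neighbor process in high dimensions. The slope of the survival probability appears to be new even for spread-out processes on $\mathbb Z^d$. Unlike [19], we obtain no rate of convergence, and our approximation is in the Kolmogorov metric rather than in total variation.

Section 2 states and proves the general theorems. Sections 3, 4 and 5 contain the three applications.

## 2. Main results

Let $\Lambda$ be a countably infinite group with identity $o$. Let $a(x,y)\ge0$ be infection rates with
$$a(x,y)=a(y,x)=a(zx,zy),\qquad a(x,x)=0,\qquad \bar a:=\sum_y a(o,y)<\infty,$$
and suppose that $\{y:a(o,y)>0\}$ generates $\Lambda$. Place arrows from $x$ to $y$ at rate $a(x,y)$ and recovery marks at each site at rate $\delta$, according to independent Poisson processes in time. A path is *open* if it moves forward in time, jumps only along arrows and meets no recovery mark. The contact process $\xi_t^B$ is the set of sites $y$ such that an open path leads from $B\times\{0\}$ to $(y,t)$. Put $Z_t^B=|\xi_t^B|$. We omit the superscript when $B=\{o\}$.

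Let $\delta_c$ be the supremum of the recovery rates at which $\xi_t$ survives forever with positive probability. We assume that $\delta_c>0$, as is always the case when $\Lambda$ is finitely generated, and **from now on $\delta=\delta_c$**. The symbols $\mathbb P_\varepsilon$ and $\mathbb E_\varepsilon$ refer to the recovery rate $\delta-\varepsilon$, where $|\varepsilon|\le\delta/2$. Without a subscript they refer to the critical process. Let $\tau_t(x,y)=\mathbb P(y\in\xi_t^{\{x\}})$.

**Definition 2.1.** The *triangle condition* holds if
$$\nabla:=\int_0^\infty\!\!\int_0^\infty\sum_{y,z}\tau_s(o,y)\,\tau_t(y,z)\,\tau_{s+t}(o,z)\,ds\,dt<\infty.\tag{2.1}$$

**Remark 2.2.** The condition in [5] requires, in particular, that this integral with last factor $\tau_{s+t}(v,z)$ be small for distant $v$. That implies (2.1), because (2.9) below gives $\tau_s(o,y)\tau_{s+t}(o,z)\le C_v\,\tau_{s+1}(o,y)\tau_{s+1+t}(v,z)$.

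Write $\mathrm{Ge}(p)$ for the geometric distribution on $\{1,2,\dots\}$ with mean $1/p$, and $d_K$ for the Kolmogorov metric. In the following theorems, $B$ is any finite non-empty set.

**Theorem 2.1.** *Assume (2.1). Then $H(B)=\lim_{t\to\infty}\mathbb EZ_t^B$ exists in $[1,\infty)$. There is a constant $\beta\in(0,\infty)$, not depending on $B$, such that as $t\to\infty$ and $y\to\infty$,*
$$\mathbb P(Z_t^B>0)\sim\frac{H(B)}{\beta t},\tag{2.2}$$
$$d_K\Big(\mathscr L(Z_t^B\mid Z_t^B>0),\ \mathrm{Ge}\big(\tfrac1{\beta t}\big)\Big)\to0,\tag{2.3}$$
$$\mathbb P\Big(\int_0^\infty Z_s^B\,ds>y\Big)\sim\frac{H(B)}{\sqrt{\pi\beta y}}.\tag{2.4}$$

**Theorem 2.2.** *Assume (2.1). There is a constant $\kappa\in(0,\infty)$, not depending on $B$, with the following properties. If $t\to\infty$ and $\varepsilon t\to w\in\mathbb R$, then, with $m=\beta\int_0^1e^{\kappa ws}ds$,*
$$\mathbb E_\varepsilon Z_t^B\to H(B)e^{\kappa w},\qquad t\,\mathbb P_\varepsilon(Z_t^B>0)\to\frac{H(B)e^{\kappa w}}m,\tag{2.5}$$
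*and (2.3) holds under $\mathbb P_\varepsilon$ with $m$ in place of $\beta$. Moreover, as $\varepsilon\downarrow0$,*
$$\mathbb P_\varepsilon(Z_t^B>0\text{ for all }t)\sim\frac{\kappa H(B)}\beta\,\varepsilon,\qquad \mathbb E_{-\varepsilon}\int_0^\infty Z_s^B\,ds\sim\frac{H(B)}{\kappa\varepsilon}.\tag{2.6}$$

A function $g$ of a set $S\subset\Lambda$ is *local* if it depends only on $S\cap F$ for some finite $F$.

**Theorem 2.3.** *Assume (2.1). There is a probability measure $\nu$ on the subsets of $\Lambda$ containing $o$ such that, for every $B$ and every local $g$,*
$$\mathbb E\,\Big|\sum_{x\in\xi_t^B}\big(g(x^{-1}\xi_t^B)-\nu(g)\big)\Big|\to0\qquad\text{as }t\to\infty.$$

We comment on these results before turning to the proofs.

**Remark 2.3.** By duality, (2.2) says that the density of the critical process started with all sites infected is asymptotic to $H(\{o\})/(\beta t)$. Likewise, (2.6) gives the slope at $\delta_c$ of the density of the upper invariant measure.

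**Remark 2.4.** Theorems 2.1 and 2.3 imply that, given survival, the configuration seen from a uniformly chosen infected site converges in law to $\nu$. The problem of finding such limits was studied by Swart [24], and was solved for subcritical processes in [23].

We assume (2.1) for the rest of this section. The letter $C$ denotes constants that may change from line to line. Put
$$u(t)=\mathbb EZ_t,\qquad u^*(t)=\max_{s\le t}u(s),\qquad \theta(t)=\mathbb P(Z_t>0),$$
and define $u_\varepsilon$ and $\theta_\varepsilon$ in the same way under $\mathbb P_\varepsilon$.

We use three standard properties of the graphical construction [1, 6, 15]. The first is duality: $\mathbb P(\xi_t^B\cap B'\ne\emptyset)$ is symmetric in $B$ and $B'$. The second is the BK inequality: the probability that two connections are made by disjoint open paths is at most the product of their probabilities. The third is Harris's inequality, which together with the Markov property gives
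$$\mathbb P_\varepsilon(Z_{t+s}^B>0)\le\mathbb E_\varepsilon\big[1-(1-\theta_\varepsilon(s))^{Z_t^B}\big].\tag{2.7}$$

We also need one deeper fact. The growth rate $\lim_t t^{-1}\log\mathbb EZ_t=\inf_{t>0}t^{-1}\log\mathbb EZ_t$ is continuous in the recovery rate, and is negative exactly when that rate exceeds $\delta_c$ (see [1, 24, 25] and [23, Theorem 0]). Hence
$$u(t)\ge1\quad\text{and}\quad u(t)=e^{o(t)}.\tag{2.8}$$

Prescribing events in a unit time interval gives
$$\begin{gathered}\mathbb P(z\in\xi_t^D)\le e^\delta\,\mathbb P(z\in\xi_{t+1}^D),\qquad \tau_1(x,y)\tau_t(y,z)\le\tau_{t+1}(x,z),\\ \sum_y\tau_t(x,y)a(y,z)\le C\tau_{t+1}(x,z).\end{gathered}\tag{2.9}$$
For the last inequality, consider the event that during $[t,t+1]$ exactly one arrow points to $z$, that it comes from $y$, and that neither $y$ nor $z$ has a recovery mark. These events are disjoint for different $y$ and have probabilities $a(y,z)e^{-\bar a-2\delta}$.

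Finally, suppose an event asserts the existence of $k$ open paths with prescribed positions. Changing the recovery rate by $\varepsilon$ during a time interval of length $t$ changes its probability by a factor of at most $e^{k|\varepsilon|t}$. Indeed, choose the paths at the lower rate. The additional recovery marks then miss them with conditional probability at least $e^{-k|\varepsilon|t}$. In particular,
$$\theta_\varepsilon(t)\le e^{|\varepsilon|t}\theta(t),\qquad |u_\varepsilon(t)-u(t)|\le(e^{|\varepsilon|t}-1)u(t).\tag{2.10}$$

We measure the influence of a finite set $D$ on the descendants of $o$ by
$$I(D)=\int_0^\infty\sum_z\tau_s(o,z)\,\mathbb P(z\in\xi_s^D)\,ds.$$
This is increasing in $D$, and (2.9) gives
$$\mathbb EI(\xi_1^D)\le e^\delta I(D),\qquad I(x^{-1}D)\le C_xI(D).\tag{2.11}$$
Fix finite sets $F_n\uparrow\Lambda$ containing $o$, and put $I_n(S)=I(S\setminus F_n)$. The next lemma is the only place where (2.1) is used directly.

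**Lemma 2.4.** *If $D$ is finite and $o\notin D$, then*
$$\mathbb E|\xi_t\cap\xi_t^D|\le Cu^*(t)I(D).\tag{2.12}$$
*There are numbers $\rho_n\to0$ such that, for all $t$ and $\varepsilon$,*
$$\mathbb E_\varepsilon\sum_{x\in\xi_t}I_n(x^{-1}\xi_t)\le\rho_n\,e^{2|\varepsilon|t}u^*(t).\tag{2.13}$$

*Proof.* If $x\in\xi_t\cap\xi_t^D$, take open paths to $(x,t)$ from $o$ and from $D$. They are disjoint until the first time $s$ at which one of them jumps onto the other. Sum over the arrow used at that time, and apply the BK inequality and the symmetry of $a$. This bounds the left side of (2.12) by
$$2\int_0^t\sum_{y,z}\tau_s(o,y)\,a(y,z)\,\mathbb P(z\in\xi_s^D)\,u(t-s)\,ds.$$
Now (2.9) gives (2.12).

For $\varepsilon=0$, the left side of (2.13) equals $\int_0^\infty\sum_{x,z}\tau_s(x,z)\mathbb P(E_{x,z,s})\,ds$. Here $E_{x,z,s}$ is the event that there is an open path from $(o,0)$ to $(x,t)$, and another from $(o,0)$ to $(z,t+s)$ that lies outside $xF_n$ at time $t$. These paths separate for the last time at some time $t-r\in(0,t)$, when one of them follows an arrow. Afterwards they are disjoint.

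Let $p_n(x,z,r,s)$ be the probability of an open path from $(o,0)$ to $(z,r+s)$ that lies outside $xF_n$ at time $r$. Sum over the separating arrow, apply the BK inequality, and translate the starting point of the remaining piece of the second path to $o$. The connection before time $t-r$ contributes $u(t-r)\le u^*(t)$. We obtain the bound $\rho_nu^*(t)$, where
$$\rho_n=2\int_0^\infty\!\!\int_0^\infty\sum_{e,x,z}a(o,e)\,\tau_r(e,x)\,\tau_s(x,z)\,p_n(x,z,r,s)\,dr\,ds.$$
We have $p_n\le\tau_{r+s}(o,z)$. With this upper bound in place of $p_n$, the integral is at most $C\nabla$, by (2.9) and the symmetry of $\tau$. Also $p_n\to0$ pointwise, since $\xi_r$ is finite. Thus $\rho_n\to0$ by dominated convergence.

For general $\varepsilon$ the recovery rate changes only during $[0,t]$. This multiplies the probability of $E_{x,z,s}$ by at most $e^{2|\varepsilon|t}$. ∎

We next give the process a genealogy. An arrow from an infected site to a healthy site creates a child, and all other arrows are ignored. Let $\mathcal S$ be the countable collection of finite sets containing $o$. For $B\in\mathcal S$, let $\Xi_t^B\subset\xi_t^B$ consist of the sites whose ancestor at time $0$ is $o$. Equivalently, $y\in\Xi_t^B$ if there is an open path from $(o,0)$ to $(y,t)$ each of whose arrows points to a site that was healthy in $\xi^B$ just beforehand. For bounded $g$ on $\mathcal S$, define
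$$K_tg(B)=\mathbb E\sum_{y\in\Xi_t^B}g(y^{-1}\xi_t^B).$$
Each infected site has exactly one ancestor at each earlier time. So the positive kernels $K_t$ form a semigroup, and for every finite $S$,
$$\mathbb E\sum_{y\in\xi_t^S}g(y^{-1}\xi_t^S)=\sum_{x\in S}K_tg(x^{-1}S).\tag{2.14}$$
Clearly $K_t1\le u(t)$. The measure $\mu_t=K_t(\{o\},\cdot)$ has mass $u(t)$. After normalization it is the law of the size-biased process seen from a uniformly chosen infected site.

**Lemma 2.5.** *If $B'\subset B$ belong to $\mathcal S$ and $g$ is local, then*
$$|K_t1(B)-K_t1(B')|\le Cu^*(t)\,I(B\setminus B'),\qquad |K_tg(B)-K_tg(B')|\le C_g\,u^*(t+1)\,I(B\setminus B').$$

*Proof.* Put $D=B\setminus B'$. The description by paths shows that $\Xi_t^B\subset\Xi_t^{B'}$ and $\Xi_t^{B'}\setminus\Xi_t^B\subset\xi_t\cap\xi_t^D$. So the first claim follows from (2.12).

Suppose that $g$ depends only on the finite set $F$. For $y\in\Xi_t^B$, the values $g(y^{-1}\xi_t^B)$ and $g(y^{-1}\xi_t^{B'})$ can differ only if $yf\in\xi_t^D$ for some $f\in F$. Both $(y,t)$ and $(yf,t)$ connect to $(y,t+1)$ with a probability $c_f>0$, independently of the past. Hence
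$$\sum_y\mathbb P(y\in\xi_t,\ yf\in\xi_t^D)\le c_f^{-1}\,\mathbb E|\xi_{t+1}\cap\xi_{t+1}^D|,$$
and (2.12) applies again. ∎

Let $\mathcal C_\eta=\{B\in\mathcal S:I(B\setminus\{o\})\le\eta\}$. By Lemma 2.5, a line of descent that visits $\mathcal C_\eta$ almost starts afresh. The following lemma supplies such visits.

**Lemma 2.6.** *For each $\eta>0$ there is $c_\eta\in(0,1)$ such that, for all $t\geq 0$ and all measures $\zeta\le\mu_t$,*
$$\zeta K_1(\mathcal C_\eta)\ge c_\eta\big(\zeta(\mathcal S)-\eta u^*(t)\big).$$

*Proof.* Choose $n$ with $\rho_n\le\eta^2e^{-\delta}/2$. By (2.13) and Markov's inequality, the sets $B$ with $I_n(B)>\eta e^{-\delta}/2$ have $\mu_t$-mass at most $\eta u^*(t)$. Take any other $B\in\mathcal S$.

Let $E$ be the event that, during $[0,1]$, no arrow starts or ends in $F_n$, there is no recovery mark at $o$, and there is one at every other site of $F_n$. Its probability is positive and does not depend on $B$. On $E$ we have $o\in\Xi_1^B$ and $\xi_1^B=\{o\}\cup D'$, where $D'$ is the state of the contact process confined to $\Lambda\setminus F_n$ and started from $B\setminus F_n$.

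The set $D'$ is independent of $E$, and $\mathbb EI(D')\le e^\delta I_n(B)\le\eta/2$ by (2.11). Thus $K_1(B,\mathcal C_\eta)\ge\mathbb P(E)/2$. ∎

**Lemma 2.7.** *We have $\bar u:=\sup_tu(t)<\infty$ and $\theta(t)\to0$.*

*Proof.* By Lemma 2.5 we can fix $\eta\le1/2$ such that $K_t1\ge u(t)-u^*(t)/2$ on $\mathcal C_\eta$ for all $t$. At any time $t$ with $u(t)=u^*(t)$, Lemma 2.6 then gives
$$u(2t+1)=\mu_{t+1}K_t1\ge\mu_{t+1}(\mathcal C_\eta)\,u(t)/2\ge c\,u(t)^2,\qquad c=c_\eta/4.$$
Consequently $c\,u^*(2t+1)\ge(c\,u^*(t))^2$ for every $t$. If $c\,u^*(t)>1$ for some $t$, iteration makes $u^*$ grow exponentially along a sequence of times, contrary to (2.8). So $\bar u\le1/c$.

From any set of at most $k$ sites, the process dies within unit time with probability bounded below by a positive function of $k$. Hence, almost surely, it either dies out or $Z_j\to\infty$ along the integers. Fatou's lemma and $\bar u<\infty$ exclude the second possibility. ∎

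We can now prove that a line of descent forgets its initial state.

**Proposition 2.8.** *For local $g$, the limit $\nu(g)=\lim_{t\to\infty}\mu_t(g)/u(t)$ exists, and*
$$K_tg(B)-\nu(g)K_t1(B)\to0\qquad\text{for every }B\in\mathcal S.$$

*Proof.* We may assume $|g|\le1$. Put $q(t)=\mu_t(g)/u(t)$. By Lemmas 2.5 and 2.7 and (2.8), for all small $\eta$ and all $t$,
$$K_t1\ge\tfrac12\quad\text{and}\quad|K_tg-q(t)K_t1|\le C\eta\,K_t1\qquad\text{on }\mathcal C_\eta.\tag{2.15}$$

Fix $R\ge1$. We claim that there is an integer $L=L(\eta)$ with the following property. If $T\ge L$, and the measures $\zeta\le R\mu_r$ and $\zeta'\le R\mu_{r'}$ satisfy $\zeta K_T1=\zeta'K_T1$, then
$$|\zeta K_Tg-\zeta'K_Tg|\le C_R\,\eta.\tag{2.16}$$
Here $r,r'\ge0$ are arbitrary, and $C_R$ does not depend on $\eta$.

Start with $\zeta_0=\zeta$ and $\zeta_0'=\zeta'$. Suppose that, for some $k\le T-1$, we have measures $\zeta_k\le R\mu_{r+k}$ and $\zeta_k'\le R\mu_{r'+k}$ with
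$$m_k:=\zeta_kK_{T-k}1=\zeta_k'K_{T-k}1.$$
Both have total mass at least $m_k/\bar u$. By Lemma 2.6 and (2.15), the integral of $K_{T-k-1}1$ over $\mathcal C_\eta$, against either $\zeta_kK_1$ or $\zeta_k'K_1$, is at least
$$d_k:=\frac{c_\eta}{2\bar u}\,\big(m_k-\eta R\bar u^2\big)_+.$$
So we can choose measures $\sigma_k\le\zeta_kK_1$ and $\sigma_k'\le\zeta_k'K_1$, supported on $\mathcal C_\eta$, for which this integral is exactly $d_k$. Set $\zeta_{k+1}=\zeta_kK_1-\sigma_k$ and $\zeta_{k+1}'=\zeta_k'K_1-\sigma_k'$. The construction continues, with $m_{k+1}=m_k-d_k$.

We have $m_0\le R\bar u$, and $(m_k-\eta R\bar u^2)_+$ decreases geometrically. Therefore $m_L\le2\eta R\bar u^2$ for a suitable $L=L(\eta)$. Now
$$\zeta K_Tg=\sum_{k<L}\sigma_kK_{T-k-1}g+\zeta_LK_{T-L}g,$$
and likewise for $\zeta'$. By (2.15), the $k$th summand in either expansion is within $C\eta d_k$ of $q(T-k-1)d_k$. The two expansions thus differ by at most $2C\eta m_0+2m_L$, which proves (2.16).

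Taking $\zeta=\mu_0/u(T)$ and $\zeta'=\mu_r/u(T+r)$ shows that $q(T)$ is Cauchy as $T\to\infty$. For the second assertion, note that $\mu_1(\{B\})\ge\mathbb P(\xi_1=B)>0$. We may therefore take $\zeta$ to be the unit mass at $B$ and $\zeta'=(K_T1(B)/u(T))\,\mu_0$. ∎

The numbers $\nu(g)$ define a probability measure on the compact space of subsets of $\Lambda$ containing $o$. We need a slightly larger class of functions. Call a bounded function on $\mathcal S$ *quasi-local* if it is a uniform limit of bounded functions $g$ that satisfy
$$|g(S)-g(S\cap F_n)|\le C_gI_n(S)\qquad\text{for all large $n$ and all }S\in\mathcal S.\tag{2.17}$$

**Proposition 2.9.** *For quasi-local $g$, the limit $\nu(g)=\lim_t\mu_t(g)/u(t)$ exists. For every finite $B$ and every $W<\infty$,*
$$\lim_{t\to\infty}\ \sup_{|\varepsilon|t\le W}\ \mathbb E_\varepsilon\Big|\sum_{x\in\xi_t^B}\big(g(x^{-1}\xi_t^B)-\nu(g)\big)\Big|=0.$$

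*Proof.* Since $\mathbb P_\varepsilon(\xi_1=B)$ is bounded below for small $\varepsilon$, the Markov property reduces the claim to $B=\{o\}$.

First let $g$ be local, and subtract a constant so that $\nu(g)=0$. The function $G(S)=\sum_{x\in S}g(x^{-1}S)$ changes by at most $C$ when one site is added or removed. By (2.14) and Lemma 2.5,
$$|\mathbb EG(\xi_s^S)|\le C\sum_{x\in S}I_n(x^{-1}S)+b_{n,s}|S|,\qquad b_{n,s}:=\max_{o\in B'\subset F_n}|K_sg(B')|.$$
Proposition 2.8 gives $b_{n,s}\to0$ as $s\to\infty$ for fixed $n$.

Consider the martingale obtained by conditioning $G(\xi_s^S)$ on the history up to time $r\le s$. Adding one infected site changes the expected future population by at most $\bar u$. So this martingale has jumps of size at most $C\bar u$, occurring at rate at most $(\delta+\bar a)Z_r^S$. Hence
$$\operatorname{Var}G(\xi_s^S)\le Cs|S|.$$
Under the monotone coupling of the recovery rates $\delta$ and $\delta-\varepsilon$, the two versions of $\xi_s^S$ differ in at most $|S|\,|u_\varepsilon(s)-u(s)|$ sites on average.

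Apply these three estimates with $S=\xi_t$. Use (2.10), (2.13) and $\mathbb E_\varepsilon\sqrt{Z_t}\le\sqrt{u_\varepsilon(t)\theta_\varepsilon(t)}$. For $|\varepsilon|(t+s)\le W$ this gives
$$\mathbb E_\varepsilon|G(\xi_{t+s})|\le Ce^{2W}\big(\rho_n+b_{n,s}+\sqrt{s\,\theta(t)}+e^{|\varepsilon|s}-1\big).$$
Let $t\to\infty$, then $s\to\infty$, and then $n\to\infty$. This proves the claim for local $g$.

If $g$ satisfies (2.17), let $g_n(S)=g(S\cap F_n)$. By (2.13),
$$\mathbb E_\varepsilon\sum_{x\in\xi_t}|g-g_n|(x^{-1}\xi_t)\le Ce^{2W}\rho_n.$$
So $\nu(g_n)$ is Cauchy, and both assertions pass from $g_n$ to $g$. They pass to uniform limits because $u_\varepsilon(t)\le e^W\bar u$. ∎

*Proof of Theorem 2.3.* This is Proposition 2.9 for local $g$ and $\varepsilon=0$. ∎

We now construct the martingale that approximates $Z_t$. For a function $f$ of finite sets, write $\partial_xf(S)=f(S\cup\{x\})-f(S\setminus\{x\})$. Let $\mathcal L_\varepsilon$ be the generator of the process under $\mathbb P_\varepsilon$.

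**Lemma 2.10.** *The limit $H(S)=\lim_t\mathbb EZ_t^S$ exists for all finite $S$. With $A=H(\{o\})$, we have $0\le\partial_xH\le A$ and $\mathcal L_0H=0$. Put*
$$\Pi(S)=\sum_{x\in S}\partial_xH(S),\qquad \Gamma(S)=\delta\sum_{x\in S}(\partial_xH(S))^2+\sum_{x\in S,\,y\notin S}a(x,y)(\partial_yH(S))^2.$$
*There are $\kappa,\beta\in(0,\infty)$ such that, as $t\to\infty$, uniformly for $|\varepsilon|t\le W$,*
$$\mathbb E_\varepsilon\Big[|H(\xi_t^B)-Z_t^B|+|\Pi(\xi_t^B)-\kappa Z_t^B|+|\Gamma(\xi_t^B)-2\beta Z_t^B|\Big]\to0.\tag{2.18}$$

*Proof.* Let $h_t(B)=\mathbb EZ_t^B$. By duality,
$$h_t(B)=\mathbb E\,\#\{y:y\xi_t\cap B\ne\emptyset\}=\mu_t(g_B),\qquad g_B(S):=\sum_{b\in B}\frac1{|bS\cap B|}.$$
The function $g_B$ is local, so $h(B)=\lim_th_t(B)/u(t)$ exists by Proposition 2.8. It is translation invariant, and $h(\{o\})=1$.

Since $\partial_xh_t(S)=\mathbb E|\xi_t^{\{x\}}\setminus\xi_t^{S\setminus\{x\}}|$, we have $0\le\partial_xh\le1$. Moreover, (2.11) and (2.12) show that for $S'\subset S$ and $x\notin S\setminus S'$,
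$$0\le\partial_xh(S')-\partial_xh(S)\le C_xI(S\setminus S').\tag{2.19}$$

Divide the identity $h_{t+s}(B)=\mathbb Eh_s(\xi_t^B)$ by $u(s)$ and let $s\to\infty$. Dominated convergence applies because $h_s(S)/u(s)\le|S|$. For $B=\{o\}$ we find that $u(t+s)/u(s)$ converges. Its limit must be $1$, since $1\le u\le\bar u$. For general $B$ we then get $\mathbb Eh(\xi_t^B)=h(B)$, and hence $\mathcal L_0h=0$.

Let $(U_x)$ be independent uniform variables on $(0,1)$, and define
$$\phi(S)=\mathbb E\,\partial_oh(\{x\in S:U_x<U_o\}).$$
Adding the sites of $S$ in the order given by $U$ shows that $h(S)=\sum_{x\in S}\phi(x^{-1}S)$. By (2.19), $\phi$ is quasi-local. Now $\mu_t(\phi)=\mathbb Eh(\xi_t)=1$, so Proposition 2.9 gives $1/u(t)\to\nu(\phi)$. Thus $u(t)$ converges to a limit $A\in[1,\bar u]$, and $H=Ah$.

The functions $H$, $\Pi$ and $\Gamma$ have the form $\sum_{x\in S}g(x^{-1}S)$, with $g$ equal to
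$$A\phi,\qquad \partial_oH,\qquad \delta(\partial_oH)^2+\sum_ya(o,y)\,1_{\{y\notin S\}}(\partial_yH)^2,$$
respectively. All three are quasi-local, by (2.19) and the uniform convergence of the last series. Their $\nu$-means are $1$ and two finite numbers, which we call $\kappa$ and $2\beta$. Then (2.18) is Proposition 2.9.

For small $\eta$, (2.19) gives $\partial_oH\ge A/2$ on $\mathcal C_\eta$, and Lemma 2.6 gives $\mu_{t+1}(\mathcal C_\eta)\ge c_\eta/2$ for all $t$. Hence $\kappa>0$ and $\beta>0$. ∎

**Lemma 2.11.** *Fix $r>0$ and $\alpha,\gamma\ge0$, and let $t\to\infty$ with $\varepsilon t\to w$. Then $\mathbb E_\varepsilon Z_{rt}^B\to H(B)e^{\kappa wr}$ and*
$$t\,\mathbb E_\varepsilon\Big[1-\exp\Big(-\frac\alpha tZ_{rt}^B-\frac\gamma{t^2}\int_0^{rt}Z_s^B\,ds\Big)\Big]\to H(B)v(r),\tag{2.20}$$
*where $v'=\gamma+\kappa wv-\beta v^2$ and $v(0)=\alpha$. The same holds with $H(\xi_{rt}^B)$ in place of $Z_{rt}^B$.*

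*Proof.* Write $M_s,\Pi_s,\Gamma_s,Z_s$ for the values of $H,\Pi,\Gamma$ and the population size at $\xi_s^B$. By (2.18) we may replace $Z_{rt}$ by $M_{rt}$ in both assertions. Each of these four quantities is at most $CZ_s$, whose mean is bounded for $s\le rt$. Therefore (2.18) also gives
$$\int_0^{rt}\mathbb E_\varepsilon\big[|Z_s-M_s|+|\Pi_s-\kappa M_s|+|\Gamma_s-2\beta M_s|\big]ds=o(t).\tag{2.21}$$

Since $\mathcal L_0H=0$, we have $\mathcal L_\varepsilon H=\varepsilon\Pi$. Thus
$$\frac d{ds}\,e^{-\varepsilon\kappa s}\,\mathbb E_\varepsilon M_s=\varepsilon e^{-\varepsilon\kappa s}\,\mathbb E_\varepsilon[\Pi_s-\kappa M_s].$$
By (2.21), the integral of this over $[0,rt]$ is $o(1)$. This proves the first assertion.

For the second, put
$$X_s=\frac{v(r-s/t)}t\,M_s+\frac\gamma{t^2}\int_0^sZ_{s'}\,ds'\ \ge0.$$
The jumps of $M$ are bounded by $A$. Dynkin's formula and a Taylor expansion give
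$$t^2\frac d{ds}\mathbb E_\varepsilon e^{-X_s}=\mathbb E_\varepsilon\Big[e^{-X_s}\Big(v'M_s-\gamma Z_s-\varepsilon t\,v\,\Pi_s+\tfrac12v^2\Gamma_s+O(Z_s/t)\Big)\Big],$$
with $v$ and $v'$ evaluated at $r-s/t$. If we replace $Z_s,\Pi_s,\Gamma_s,\varepsilon t$ by $M_s,\kappa M_s,2\beta M_s,w$, the four main terms cancel by the equation for $v$. Hence (2.21) gives $\mathbb E_\varepsilon e^{-X_{rt}}=e^{-X_0}+o(1/t)$. Since $X_0=v(r)H(B)/t$, this proves (2.20). ∎

*Proof of Theorems 2.1 and 2.2.* The existence of $H$ is part of Lemma 2.10, and $H(B)\ge1$ by (2.8). For $\gamma=0$, the solution in Lemma 2.11 is
$$v(r)=\frac{\alpha e^{\kappa wr}}{1+\alpha m_r},\qquad m_r=\beta\int_0^re^{\kappa ws}ds.\tag{2.22}$$

We first show that
$$\theta(t)\le C/t.\tag{2.23}$$
Let $L=4A/\beta$, and for large $s$ put $t=L/\theta(s)$. By Lemma 2.7, $t\to\infty$ as $s\to\infty$, and eventually $1-\theta(s)\ge e^{-2L/t}$. So (2.7), (2.20) and (2.22), with $\varepsilon=0$, give
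$$\theta\big(s+L/\theta(s)\big)\le\mathbb E\big[1-e^{-2LZ_t/t}\big]\le\frac{2A}{\beta t}=\frac{\theta(s)}2$$
for all $s$ at least some $s_0$. Define $s_{k+1}=s_k+L/\theta(s_k)$. Then $\theta(s_j)\ge2^{k-j}\theta(s_k)$ for $j\le k$, and so $s_{k+1}\le s_0+2L/\theta(s_k)$. For $t\in[s_k,s_{k+1}]$ it follows that $t\theta(t)\le s_0+2L$. This proves (2.23).

Now let $t\to\infty$ with $\varepsilon t\to w$. Letting $\alpha\to\infty$ in (2.20), with $r=1$ and $\gamma=0$, gives
$$\liminf\,t\,\mathbb P_\varepsilon(Z_t^B>0)\ge H(B)e^{\kappa w}/m_1.$$
For the reverse bound, fix $r\in(0,1)$. By (2.10) and (2.23), there is a fixed $\alpha$ such that $1-\theta_\varepsilon((1-r)t)\ge e^{-\alpha/t}$ for large $t$. Then (2.7) and (2.20) give
$$\limsup\,t\,\mathbb P_\varepsilon(Z_t^B>0)\le H(B)v(r)\le H(B)e^{\kappa wr}/m_r.$$
Let $r\uparrow1$. Together with Lemma 2.11 this proves (2.5), and (2.2) is the case $\varepsilon=0$.

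Dividing (2.20) by the survival probability yields
$$\mathbb E_\varepsilon\big[e^{-\alpha Z_t^B/t}\mid Z_t^B>0\big]\to\frac1{1+\alpha m_1}.$$
Thus, given survival, $Z_t^B/t$ converges to the exponential law with mean $m_1=m$. A $\mathrm{Ge}(1/(mt))$ variable divided by $t$ has the same limit. The limiting distribution function is continuous, so the convergence is uniform. This proves (2.3) and its near-critical version.

For (2.4), let $Y=\int_0^\infty Z_s^B\,ds$. Take $\varepsilon=\alpha=0$ and $\gamma=1$, so that $v(r)=\beta^{-1/2}\tanh(\beta^{1/2}r)$. Replacing $\int_0^{rt}Z_s^B\,ds$ by $Y$ changes the left side of (2.20) by at most $t\,\mathbb P(Z_{rt}^B>0)\le C/r$. Letting $r\to\infty$ gives
$$1-\mathbb Ee^{-qY}\sim H(B)\sqrt{q/\beta}\qquad\text{as }q\downarrow0.$$
By Karamata's Tauberian theorem for monotone functions [10, Section XIII.5], this is equivalent to (2.4).

For the first relation in (2.6), let $\varepsilon>0$ and $q=\varepsilon/(2A\delta)$. Since $\mathcal L_0H=0$, infections increase $H$ at total rate $\delta\Pi$. The sum of the squared jumps of $H$, weighted by their rates under $\mathbb P_\varepsilon$, is therefore at most $2A\delta\Pi$. Using $e^x-1\le x+x^2$ for $|x|\le1$, we find
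$$\mathcal L_\varepsilon e^{-qH}\le e^{-qH}\big(-q\varepsilon\Pi+2A\delta q^2\Pi\big)=0.$$
So $e^{-qH(\xi_t)}$ is a supermartingale, and the process started from $S$ dies out with probability at most $e^{-qH(S)}$. In the other direction, (2.10) and (2.23) give $\theta_\varepsilon(1/\varepsilon)\le C\varepsilon$. By the Markov property and (2.7), for every $r>0$ and all small $\varepsilon$,
$$\mathbb E_\varepsilon\big[1-e^{-qH(\xi_{r/\varepsilon}^B)}\big]\le\mathbb P_\varepsilon(Z_t^B>0\text{ for all }t)\le\mathbb E_\varepsilon\big[1-e^{-2C\varepsilon Z_{r/\varepsilon}^B}\big].$$
Apply Lemma 2.11 with $t=1/\varepsilon$ and $w=1$. Each side is asymptotic to $\varepsilon H(B)v(r)$, with its own positive value of $\alpha$. By (2.22), $v(r)\to\kappa/\beta$ as $r\to\infty$ for every $\alpha>0$. This proves the first relation.

Finally,
$$\varepsilon\,\mathbb E_{-\varepsilon}\int_0^\infty Z_s^B\,ds=\int_0^\infty\mathbb E_{-\varepsilon}Z_{r/\varepsilon}^B\,dr,$$
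and the integrand on the right converges to $H(B)e^{-\kappa r}$ by Lemma 2.11. Choose $r_0$ with $Ae^{-\kappa r_0}<1/2$. Since $u_{-\varepsilon}$ is submultiplicative, for small $\varepsilon$ the integrand is at most $|B|\,\bar u\,2^{-\lfloor r/r_0\rfloor}$. Dominated convergence completes the proof of (2.6). ∎

## 3. Application to regular trees

The regular tree of degree $b+1$ is a Cayley graph of the free product of $b+1$ groups of order two. Let $a(x,y)=1$ for neighbors and $a(x,y)=0$ otherwise. For $b\ge2$ the contact process has distinct thresholds for global and local survival [15], and $\delta_c$ corresponds to global survival. Morrow, Schinazi and Zhang [17] proved that the critical mean is bounded. The triangle condition is due to Wu [26] for large degrees and to Schonmann [22] in general.

**Theorem 3.1.** *The conclusions of Theorems 2.1–2.3 hold on every regular tree of degree at least three.*

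This follows from [22] and Remark 2.2. We give a direct route through the following criterion, which is also used in the next section.

**Lemma 3.2.** *On any group, if $\tau_t(o,o)\le Ce^{-ct}$ for some $c>0$, then (2.1) holds.*

*Proof.* By symmetry and the Markov property, $\tau_t(o,z)^2\le\tau_{2t}(o,o)$. Hence
$$\nabla\le C\int_0^\infty\!\!\int_0^\infty u(s)u(t)e^{-c(s+t)}\,ds\,dt,$$
which is finite by (2.8). ∎

*Proof of Theorem 3.1.* Let $l$ be a height function with $l(o)=0$, such that each site has one neighbor a level below it and $b$ neighbors a level above. At the threshold for global survival, $\mathbb E\sum_{x\in\xi_t}b^{-l(x)/2}$ decays exponentially in $t$. This is the main step in the separation of the two thresholds; see [15, Part I, Section 4]. The sum includes the term $\tau_t(o,o)$, so Lemma 3.2 applies. ∎

## 4. Application to nonamenable groups

Schonmann [28] proved mean-field bounds for the contact process on highly nonamenable graphs. The comparison in the next proof is of the kind used there, and our theorems turn it into exact asymptotics.

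**Theorem 4.1.** *Let $Q$ be the transition kernel of a symmetric irreducible random walk on $\Lambda$, with operator norm $\varrho<1/2$ on $\ell^2(\Lambda)$. Then the conclusions of Theorems 2.1–2.3 hold for the rates $a(x,y)=Q(x,y)$, $x\ne y$.*

**Remark 4.1.** On a finitely generated nonamenable group, the kernel $P$ of lazy simple random walk has norm less than one, by Kesten's amenability criterion. Theorem 4.1 therefore applies to $Q=P^k$ for all sufficiently large $k$.

*Proof of Theorem 4.1.* From a finite set $S$, new infections occur at rate
$$|S|-\langle1_S,Q1_S\rangle\ge(1-\varrho)|S|.$$
If the recovery rate is less than $1-\varrho$, the jump chain of the population size dominates a random walk with positive drift, and the process survives. Thus $\delta_c\ge1-\varrho>0$. Domination by branching random walk gives
$$\tau_t(o,o)\le e^{-\delta_ct}e^{tQ}(o,o)\le e^{-(1-2\varrho)t}.$$
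Now apply Lemma 3.2. ∎

## 5. Application to the integer lattice

On $\mathbb Z^d$, the nearest-neighbor process has $a(x,y)$ constant on neighboring pairs and zero otherwise. The spread-out process of range $L$ has $a(x,y)$ constant on $0<\|x-y\|_\infty\le L$ and zero otherwise.

**Theorem 5.1.** *The conclusions of Theorems 2.1–2.3 hold for the nearest-neighbor process when $d$ is sufficiently large, and for the spread-out process when $d>4$ and $L$ is sufficiently large.*

**Remark 5.1.** In the spread-out case, the convergence of the mean and statements (2.2) and (2.3) are due to [11–13]. Those papers also describe the spatial scaling of the process, which we do not. To our knowledge, (2.2) and (2.3) are new in the nearest-neighbor case. The first relation in (2.6) appears to have been known only up to constant factors in both cases [5, 21].

*Proof of Theorem 5.1.* Sakai [21] proved the triangle condition of [5] in both cases. By Remark 2.2, (2.1) holds. ∎
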